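\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\N{\mathbb N}\def\Z{\mathbb Z}
\def\P{\mathbb P}\def\E{\mathbb E}\def\e{\mathrm e}
\def\Var{\operatorname{Var}}\def\Cov{\operatorname{Cov}}
\def\<{\langle}\def\>{\rangle}

\begin{document}

\title[The transition to chaos for log-correlated fields]{The Transition to Chaos for the Extremal Process of Log-Correlated Gaussian Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the extremes of a log-correlated Gaussian field on a box $V_N\subset\Z^d$ respond to Ornstein--Uhlenbeck noise of strength $t$. The covariance is only assumed to be logarithmic up to bounded errors. We show that the probability that the maximiser stays in its cluster is, asymptotically and uniformly in $t$, an explicit universal function of $t\ln|V_N|$. On this time scale the clusters form a Cox process and move as independent Brownian motions with drift. Stronger noise resamples them, but leaves their random intensity unchanged as long as $t\to0$. The maximum splits into a polynomial of arbitrarily slowly growing degree and an asymptotically independent Gumbel variable. The Hermite spectrum of the latter has a universal limit, which begins at degree $\frac12\ln|V_N|$.
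\end{abstract}

\subjclass[2020]{60G15, 60G70, 82B44}
\keywords{Log-correlated fields, Gaussian free field, extremal processes, disorder chaos, noise sensitivity}
\maketitle

\section{Introduction}

The extremes of the main examples of log-correlated fields are by now well understood. The centred maximum converges to a Gumbel variable with a random shift \cite{DRZ}. The high points come in clusters, whose locations and heights form a Cox process; see \cite{BL1,BL2} for the two-dimensional discrete Gaussian free field and \cite{BH} for branching Brownian motion. Less is known about the stability of this picture under a small change of the field. For a disordered system this is the problem of \emph{disorder chaos}. The transition from stability to chaos has been located in a few models, among them the pure spherical spin glasses \cite{Su} and Brownian last passage percolation \cite{GH}.

Let $\phi$ be a centred Gaussian field with covariance $\Sigma$, let $\phi(t)$ be its evolution under the Ornstein--Uhlenbeck dynamics, and let $I(t)$ be the maximiser of $\phi(t)$. Chatterjee \cite{Ch08,Ch14} proved that
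\begin{equation}\label{chatterjee}
0\le \E\,\Sigma(I(0),I(t))\le \frac{\Var(\max\phi)}{1-\e^{-t}},
\end{equation}
and showed that the free field on an $N\times N$ box is chaotic. The variance of its maximum is now known to be bounded \cite{BZ,Di}. Hence \eqref{chatterjee} shows that $I(t)$ is at distance $N^{1-o(1)}$ from $I(0)$ when $t\ln N\to\infty$. Times of order $1/\ln N$ appear in the work of Biskup and Louidor \cite{BL1,BL2}. They observed that such a perturbation moves the high local maxima of the free field by independent Gaussian amounts, and they deduced the Cox structure of the extremal process from a theorem of Liggett \cite{Li}. Their argument has been carried over to the four-dimensional membrane model \cite{GLZ}.

These results leave several questions open. Is there a law for the crossover from stability to chaos that holds for all log-correlated fields? What survives when $t$ is small but much larger than $1/\ln N$? And which part of the fluctuation of the maximum is sensitive to noise?

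In this article we answer these questions in every dimension. We use only the two covariance bounds under which Ding, Roy and Zeitouni \cite{DRZ} proved tightness of the maximum. Under these bounds the maximum need not converge in law. Nevertheless the crossover function and the noise-sensitive part of the maximum do converge, and their limits are the same for all fields.

At times of order $1/\ln N$ we follow the method of Biskup and Louidor. As in \cite{BL1,BH}, we record the location of each cluster as an additional coordinate, which keeps different clusters apart in the limit. The main new ingredient is an estimate on pairs of near-maxima at two different times, uniform in their distance and in the time (Proposition \ref{twotime}). It shows that observables of the extremal process have asymptotically no Hermite components of degree $j$ with $1\ll j\ll\ln N$. This gives access to the longer time scales.

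Section 2 introduces the fields, the dynamics and the extremal process, and Section 3 states the results. Section 4 contains the estimates on near-maxima. In Section 5 we describe the motion of the clusters. The theorems are proved in Sections 6 and 7.

\section{The dynamics}

Fix $d\ge1$. Let $V_N=\{0,\dots,N-1\}^d$ and $V_N^\delta=V_N\cap[\delta N,(1-\delta)N]^d$, and write $|\cdot|$ for the supremum norm. For each $N$, let $\phi=(\phi_x)_{x\in V_N}$ be a centred Gaussian field with covariance $\Sigma$. We make the following two assumptions, which are (A.0) and (A.1) of \cite{DRZ}.
\begin{itemize}
\item[(A0)] There is $c_0$ such that, for all $N$ and $x,y\in V_N$, we have $\Var\phi_x\le\ln N+c_0$ and
\[
\E(\phi_x-\phi_y)^2+|\Var\phi_x-\Var\phi_y|\le2\ln(|x-y|\vee1)+c_0 .
\]
\item[(A1)] For each $\delta>0$ there is $c_\delta$ such that, for all $N$ and $x,y\in V_N^\delta$,
\[
\Bigl|\Sigma(x,y)-\ln\frac{N}{|x-y|\vee1}\Bigr|\le c_\delta .
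\]
\end{itemize}
So that maximisers are unique, we also assume that $\phi_x\ne\phi_y$ a.s.\ for $x\ne y$. Suitably normalised, the two-dimensional free field and the four-dimensional membrane model \cite{Sc} are examples. Set
\[
\alpha=\sqrt{2d},\qquad m_N=\alpha\ln N-\frac3{2\alpha}\ln\ln N,\qquad H=\ln|V_N|=d\ln N,
\]
and $M_N=\max_x\phi_x$. By Theorem 1.2 of \cite{DRZ}, the sequence $M_N-m_N$ is tight. By Proposition 1.1 of \cite{DRZ}, for $u\ge1$ and $A\subset V_N$,
\begin{align}
\P(M_N\ge m_N+u)&\le Cu\,\e^{-\alpha u},\label{righttail}\\
\P\Bigl(\max_{x\in A}\phi_x\ge m_N-u\Bigr)&\le C\bigl(|A|/|V_N|\bigr)^{1/2}\e^{\alpha u}.\label{subset}
\end{align}
Here and below, $c$ and $C$ are positive constants that do not depend on $N$.

Let $W$ be a Brownian motion in $\R^{V_N}$ with covariance $\Sigma$, independent of $\phi$. The Ornstein--Uhlenbeck dynamics is the stationary and reversible Markov process
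\begin{equation}\label{ou}
\phi(t)=\e^{-t}\bigl(\phi+W(\e^{2t}-1)\bigr),\qquad t\ge0 .
\end{equation}
Its semigroup is $P_t=\sum_{j\ge0}\e^{-jt}Q_j$, where $Q_0+\dots+Q_j$ is the orthogonal projection in $L^2$ onto the polynomials in $\phi$ of degree at most $j$. We rescale time and height by
\[
X_x(\tau)=\alpha\bigl(\phi_x(\tau/H)-m_N\bigr),
\]
and write $X^*(\tau)=\max_xX_x(\tau)$ and $\Gamma_\tau(K)=\{x:X_x(\tau)\ge-K\}$.

To define the extremal process, cut $V_N$ into boxes along a grid of mesh $\lfloor\sqrt N\rfloor$. For a box $B$, let $q_B\in[0,1]^d$ be its lowest corner divided by $N$, and let $h_B(\tau)=\max_{x\in B}X_x(\tau)$. Let $\Delta^B(\tau)$ be the list of the numbers $X_x(\tau)-h_B(\tau)$, $x\in B$, in decreasing order and continued by $-\infty$. The mark $(q_B,\Delta^B(\tau))$ lies in the compact space
\[
\mathcal S=[0,1]^d\times\{\Delta\in[-\infty,0]^\N:\ 0=\Delta_1\ge\Delta_2\ge\dots\}.
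\]
The extremal process at time $\tau$ is
\begin{equation}
\eta_N(\tau)=\sum_B\delta_{(q_B,\,\Delta^B(\tau),\,h_B(\tau))}.
\end{equation}
It takes values in the space $\mathcal N$ of point measures on $\mathcal S\times\R$ with finitely many atoms above each height. Convergence in $\mathcal N$ means convergence of $\<\eta,f\>=\int f\,d\eta$ for all bounded continuous $f$ that vanish below some height. This space is Polish. We choose its metric so that two measures that agree above height $-K$ are within distance $\e^{-K}$.

The limiting dynamics is the following. Let $Y(\tau)=2w(\tau)-2\tau$, where $w$ is a standard Brownian motion, and let $Y_i$ be independent copies of $Y$. For a point process $\eta=\sum_i\delta_{(\sigma_i,p_i)}$ independent of them, put
\begin{equation}\label{evolve}
\eta(\tau)=\sum_i\delta_{(\sigma_i,\,p_i(\tau))},\qquad p_i(\tau)=p_i+Y_i(\tau).
\end{equation}

\section{The dynamical convergence results}

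We begin with the crossover. For $\beta<\infty$, let $\mathcal G_{\beta,t}$ be the probability measure on $V_N$ proportional to $\e^{\beta\phi_x(t)}$. Let $\mathcal G_{\infty,t}$ be the unit mass at $I(t)$. Take for $(p_i)$ a Poisson process with intensity $\e^{-h}dh$, and define
\begin{equation}\label{thetab}
\Theta_b(\tau)=\E\Biggl[\frac{\sum_i\e^{bp_i}\e^{bp_i(\tau)}}{\sum_i\e^{bp_i}\,\sum_i\e^{bp_i(\tau)}}\Biggr],\qquad 1<b<\infty .
\end{equation}
With $\xi$ a standard Gaussian variable and $\Phi$ its distribution function, define also
\begin{equation}\label{theta}
\Theta_\infty(\tau)=\E\Biggl[\frac1{\Phi(\xi)+\e^{2\tau-2\sqrt\tau\,\xi}\,\Phi(2\sqrt\tau-\xi)}\Biggr].
\end{equation}

\begin{theorem}\label{crossover}
Let $\beta\in(\alpha,\infty]$, and let $r_N\to\infty$ with $r_N/N\to0$. Then
\[
\lim_{N\to\infty}\ \sup_{t\ge0}\Bigl|\E\bigl[\mathcal G_{\beta,0}\otimes\mathcal G_{\beta,t}(|x-y|\le r_N)\bigr]-\Theta_{\beta/\alpha}(tH)\Bigr|=0 .
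\]
If the smallest eigenvalue of $\Sigma$ is bounded away from zero, then also
\[
\lim_{N\to\infty}\ \sup_{t\ge0}\bigl|\P(I(0)=I(t))-\Theta_\infty(tH)\bigr|=0 .
\]
\end{theorem}

The eigenvalue condition holds for the free field and for the membrane model, since their inverse covariances are bounded operators. The next theorem describes the whole extremal process in the critical window $t\asymp1/H$.

\begin{theorem}\label{window}
The sequence $\eta_N(0)$ is tight in $\mathcal N$. Suppose that it converges in law to $\eta$ along a subsequence.
\begin{itemize}
\item[(i)] $\eta$ is a Cox process with intensity $Z(d\sigma)\,\e^{-h}dh$. Here $Z$ is a random measure on $\mathcal S$ with total mass $|Z|\in(0,\infty)$, and its projection to $[0,1]^d$ has a.s.\ no atoms.
\item[(ii)] Along the same subsequence, $(\eta_N(\tau))_{\tau\ge0}$ converges in law in $C(\R_+,\mathcal N)$ to the process \eqref{evolve}.
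\end{itemize}
\end{theorem}

\begin{remark}
Subsequences cannot be avoided, since (A0) and (A1) are preserved if one adds the same independent standard Gaussian to all sites for even $N$ only. For the free field, $\eta_N(0)$ converges and (i) is due to Biskup and Louidor \cite{BL1,BL2}. In that case the two-time marginals in (ii) can also be extracted from their proofs.
\end{remark}

\begin{remark}
By (ii), $X^*(\tau)$ converges along the subsequence to $\ln|Z|+R(\tau)$, where $R$ is independent of $Z$. The process $R$ is the stationary process with Gumbel marginals of Brown and Resnick \cite{BR}. The expression \eqref{theta} is its concurrence probability, as computed by Dombry, Ribatet and Stoev \cite{DRS}.
\end{remark}

Beyond the critical window the clusters are resampled, but their intensity persists.

\begin{theorem}\label{beyond}
Suppose that $t_NH\to\infty$. Every limit point of $(\eta_N(0),\eta_N(t_NH))$ is a pair of Cox processes as in Theorem \ref{window}, which are conditionally independent Poisson processes given their random measures $(Z,Z')$. If moreover $t_N\to0$, then $Z'=Z$ a.s.
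\end{theorem}

Finally, the degree in the Hermite expansion separates the random shift from the Gumbel variable.

\begin{theorem}\label{spectrum}
Let $J_N\to\infty$ with $J_N/H\to0$, and write $X^*=X^*(0)$.
\begin{itemize}
\item[(i)] The measures $\nu_N=\sum_{j\ge J_N}\|Q_jX^*\|_2^2\,\delta_{j/H}$ converge weakly to the measure $\nu$ on $(0,\infty)$ determined by
\begin{equation}\label{nu}
\int x\,\e^{-\tau x}\,\nu(dx)=2\Theta_\infty(\tau),\qquad\tau>0 .
\end{equation}
Its total mass is $\pi^2/6$, the smallest point of its support is $1/2$, and $\nu(\{1/2\})=0$.
\item[(ii)] Along any subsequence as in Theorem \ref{window}, the pair
\[
\Bigl(\sum_{j<J_N}Q_jX^*,\ \sum_{j\ge J_N}Q_jX^*\Bigr)
\]
converges in law to $(\ln|Z|+\gamma,\ R(0)-\gamma)$. Here $\gamma$ is Euler's constant, and $R(0)$ is a standard Gumbel variable independent of $Z$. In particular, the second component converges along the full sequence.
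\end{itemize}
\end{theorem}

\begin{remark}
By (i), for every sequence $D_N\to\infty$ with $D_N\le\frac12\ln|V_N|$,
\[
\min_{\deg P\le D_N}\E\bigl(M_N-P(\phi)\bigr)^2\longrightarrow\frac{\pi^2}{12d}.
\]
Thus all these degrees approximate the maximum equally well. Degree $(\frac12+\epsilon)\ln|V_N|$ does strictly better, for any $\epsilon>0$.
\end{remark}

\section{Properties of the near-maxima}

We compare the field with a branching random walk by means of the following standard form of Slepian's lemma.

\begin{lemma}\label{slepian}
Let $(U_p)$ and $(U^*_p)$ be centred Gaussian vectors with $\Var U_p\le\Var U^*_p=v$ for all $p$. Suppose that, for all $p,q$,
\[
\E(U_p-U_q)^2+|\Var U_p-\Var U_q|\le\E(U^*_p-U^*_q)^2 .
\]
Then $\P(\exists p:U_p\ge u_p)\le2\,\P(\exists p:U^*_p\ge u_p)$ for all real numbers $u_p$.
\end{lemma}

\begin{proof}
Let $s_p=(v-\Var U_p)^{1/2}$, and let $\xi$ be an independent standard Gaussian. The vector $(U_p+s_p\xi)$ has variances $v$. Its increments are dominated by those of $U^*$, since $(s_p-s_q)^2\le|s_p^2-s_q^2|$. Apply Slepian's lemma to it and use $\P(\xi\ge0)=1/2$.
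\end{proof}

Let $S$ be the branching random walk on the $2^d$-ary tree with independent centred Gaussian steps of variance $\ln2$. Let $S^*_j$ be its maximum in generation $j$, and let $a_j=\alpha j\ln2-\frac3{2\alpha}\ln(j+1)$. It is classical (see e.g.\ \cite{Ma}) that
\begin{equation}\label{brw}
c(1+z)\e^{-\alpha z}\le\P(S^*_j\ge a_j+z)\le C(1+z)\e^{-\alpha z},\qquad j\ge1,\quad0\le z\le c\sqrt j .
\end{equation}
For larger $z$, a union bound gives the upper bound $(j+1)^{3/2}\e^{-\alpha z}\le Cz^3\e^{-\alpha z}$. Hence, for every $\kappa\in(0,1)$,
\begin{equation}\label{brwup}
\P(S^*_j\ge a_j+z)\le C_\kappa\e^{-\kappa\alpha z},\qquad j\ge0,\quad z\in\R .
\end{equation}
For $s\ge1$, take $j=\lceil C's^2\rceil$ with $C'$ a large constant. The lower bound in \eqref{brw} then gives
\begin{equation}\label{brwlow}
\P(S^*_j\ge\alpha j\ln2+s)\ge cs^{-3}\e^{-\alpha s}.
\end{equation}
The next lemma says that \eqref{brwup} survives the addition of light-tailed variables at the leaves.

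\begin{lemma}\label{marks}
Let $\beta>\alpha$, $\kappa\in(0,1)$ and $A<\infty$. Attach to the vertices $v$ of generation $k$ i.i.d.\ variables $T_v$, independent of $S$, with $\P(T_v\ge y)\le A\e^{-\beta y}$ for $y\ge0$. Then, for $z\in\R$ and $y\ge0$,
\begin{align}
\P(\exists v:S(v)+T_v\ge a_k+z)&\le C\e^{-\kappa\alpha z},\label{marks1}\\
\P(\exists v:T_v\ge y,\ S(v)+T_v\ge a_k+z)&\le C\e^{-\kappa\alpha z-cy}.\label{marks2}
\end{align}
The constants depend only on $d,\beta,\kappa$ and $A$.
\end{lemma}

\begin{proof}
Fix $\epsilon>0$ with $(1+\epsilon)\alpha<\beta$. For an integer $l\geq1$, let $s=(1+\epsilon)l$ and let $j$ be as in \eqref{brwlow}. Let $E_v$ be the event that $v$ has a descendant $v'$ in generation $k+j$ with $S(v')-S(v)\ge\alpha j\ln2+s$. These events are independent of each other and of the first $k$ generations. By \eqref{brwlow}, there is $l_0$ such that $\P(T_v\ge l)\le\P(E_v)$ for $l\ge l_0$. For such $l$, since $a_{k+j}\le a_k+\alpha j\ln2$,
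\begin{align*}
&\P\bigl(\exists v:T_v\in[l,l+1),\ S(v)+T_v\ge a_k+z\bigr)\\
&\qquad\le\P\bigl(\exists v:E_v\text{ holds and }S(v)\ge a_k+z-l-1\bigr)\\
&\qquad\le\P\bigl(S^*_{k+j}\ge a_{k+j}+z+\epsilon l-1\bigr)\le C\e^{-\kappa\alpha(z+\epsilon l)}.
\end{align*}
The vertices with $T_v<l_0$ contribute at most $\P(S^*_k\ge a_k+z-l_0)\le C\e^{-\kappa\alpha z}$. Summing over $l$ gives both bounds.
\end{proof}

Let $L=\lceil\log_2N\rceil$. We identify generation $j$ of the tree with the dyadic subcubes of $\{0,\dots,2^L-1\}^d$ of side $2^{L-j}$. Write $[x]_j$ for the one that contains $x$, and $x\wedge x'$ for the largest $j$ with $[x]_j=[x']_j$. For fixed $\delta>0$, the sets
\[
\Pi_k=\bigl\{(x,y)\in V_N^\delta\times V_N^\delta:\ 2^{L-k-1}<|x-y|\vee1\le2^{L-k}\bigr\},\qquad0\le k\le L,
\]
partition $V_N^\delta\times V_N^\delta$. By (A1), $\Sigma(x,y)=k\ln2+O(1)$ on $\Pi_k$. Put $\bar k=1+\min(k,L-k)$.

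We can now prove the central estimate. At $t=0$ it is a quantitative form of the fact that near-maxima are either very close or very far apart \cite{ABK,DZ,DRZ}. The idea of applying a Gaussian comparison to sums over pairs is due to Ding and Zeitouni \cite{DZ}.

\begin{proposition}\label{twotime}
For $\delta>0$ and $\kappa\in(0,1)$ there are $c,C$ such that, for all large $N$, all $0\le k\le L$ and all $t,u\ge0$,
\[
\P\bigl(\exists(x,y)\in\Pi_k:\ \phi_x(0)\ge m_N-u,\ \phi_y(t)\ge m_N-u\bigr)\le C\e^{2\alpha u}\,\bar k^{-3\kappa/2}\,\e^{-ck\min(t,1)} .
\]
\end{proposition}

\begin{proof}
For $(x,y)\in\Pi_k$, the cube $[y]_k$ is one of $3^d$ translates of $[x]_k$. By a union bound we may restrict to the pairs for which this translation is a fixed one. Let $\rho=\e^{-t}$ and $\theta=\sqrt{(1+\rho)/2}$. For $p=(x,y)$, put $U_p=\phi_x(0)+\phi_y(t)$. Then $\Var U_p=(2L+2\rho k)\ln2+O(1)$.

Let $\ell$ be an integer to be chosen. For each $v$ in generation $k$, take two further copies $S'_v,S''_v$ of $S$, all independent. The position of a site $x$ inside $[x]_k$ corresponds to a vertex of generation $L-k$. Let $\hat x$ be the first descendant of that vertex in generation $L-k+\ell$. Define
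\[
U^*_p=2\theta S(v)+S'_v(\hat x)+S''_v(\hat y),\qquad v=[x]_k .
\]
Then $\Var U^*_p=(2L+2\rho k+2\ell)\ln2$. For $q=(x',y')\ne p$ we have
\[
\Cov(U_p,U_q)=\Sigma(x,x')+\Sigma(y,y')+\rho\,\Sigma(x,y')+\rho\,\Sigma(y,x').
\]
Let $j=x\wedge x'$. If $j<k$, the four distances involved are at most $3\cdot2^{L-j}$, so that
\[
\Cov(U_p,U_q)\ge(2+2\rho)j\ln2-C=\Cov(U^*_p,U^*_q)-C .
\]
If $j\ge k$, then also $j'=y\wedge y'\ge k$, and $|x-y'|$ and $|y-x'|$ are at most $2^{L-k+1}$. At most one of the equalities $x=x'$, $y=y'$ holds. Hence
\[
\Cov(U_p,U_q)\ge(j+j'+2\rho k)\ln2-C\ge\Cov(U^*_p,U^*_q)-\ell\ln2-C .
\]
In both cases $\E(U^*_p-U^*_q)^2\ge\E(U_p-U_q)^2+2\ell\ln2-C$, with $C$ independent of $\ell$. So Lemma \ref{slepian} applies once $\ell$ is a large constant.

Let $M'_v,M''_v$ be the maxima of $S'_v,S''_v$ in generation $L-k+\ell$, and set
\[
T_v=\frac{M'_v+M''_v-2a_{L-k+\ell}}{2\theta},\qquad z=\frac{m_N-u-a_{L-k+\ell}}{\theta}-a_k .
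\]
The event in the proposition forces $\max_pU_p\ge2m_N-2u$. Its probability is therefore at most $2\cdot3^d\,\P(\exists v:S(v)+T_v\ge a_k+z)$. By \eqref{brwup}, the variables $M'_v-a_{L-k+\ell}$ and $M''_v-a_{L-k+\ell}$ have bounded exponential moments of order $0.9\alpha$. They are independent and $2\theta\ge\sqrt2$, so $\P(T_v\ge y)\le C\e^{-1.2\alpha y}$ for $y\geq0$. Thus \eqref{marks1} bounds our probability by $C\e^{-\kappa\alpha z}$.

It remains to estimate $z$. We have
\[
m_N-a_{L-k+\ell}-a_k=\frac3{2\alpha}\ln\frac{(k+1)(L-k+1)}{L+1}+O(1)\ge\frac3{2\alpha}\ln\bar k-C .
\]
Moreover, $1+c\min(t,1)\le1/\theta\le\sqrt2$ and $a_k\ge ck-C$. Consequently
\begin{align*}
z&=\frac{m_N-a_{L-k+\ell}-a_k-u}\theta+\Bigl(\frac1\theta-1\Bigr)a_k\\
&\ge\frac3{2\alpha}\ln\bar k+ck\min(t,1)-2u-C .\qedhere
\end{align*}
\end{proof}

We collect the facts that we need at a fixed time. Let $\mathcal A(K,r)$ be the event on which the following hold:
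\begin{itemize}
\item $X^*(0)\le r$ and $\Gamma_0(K)\subset V_N^{1/r}$;
\item two sites of $\Gamma_0(K)$ in the same box are at distance at most $r$;
\item two sites of $\Gamma_0(K)$ in different boxes are at distance at least $N/r$.
\end{itemize}
On this event $|\Gamma_0(K)|\le(r+1)^{2d}$. Let $M_N^\delta$ be the maximum of $\phi$ on $V_N^\delta$.

\begin{lemma}\label{static}
\begin{itemize}
\item[(i)] For every $K\ge0$, $\lim_{r\to\infty}\limsup_N\P(\mathcal A(K,r)^c)=0$. In particular, $|\Gamma_0(K)|$ is tight.
\item[(ii)] For $b>1$, the sum $\sum_{x\notin\Gamma_0(K)}\e^{bX_x(0)}$ tends to zero in probability as $K\to\infty$, uniformly in $N$.
\item[(iii)] There is $\delta_0>0$ such that $\P(M_N^\delta\le m_N-u)\le C\e^{-cu^2}$ for all $\delta\in[0,\delta_0]$, $u\ge0$ and large $N$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The first condition in $\mathcal A(K,r)$ is handled by \eqref{righttail} and \eqref{subset}. Given $\epsilon>0$, choose $\delta$ such that $\Gamma_0(K)\subset V_N^\delta$ with probability at least $1-\epsilon$ for large $N$. A pair in $\Pi_k$ with $r<|x-y|<N/r$ has $\bar k\ge\log_2r$. We apply Proposition \ref{twotime} with $t=0$ and $\kappa=5/6$, and sum over these $k$. The probability that $\Gamma_0(K)$ contains such a pair is then at most $C(\ln r)^{-1/4}$. Finally, the sites within distance $r$ of another box form a vanishing fraction of $V_N$. By \eqref{subset}, $\Gamma_0(K)$ avoids them with probability tending to one.

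(ii) Let $\beta=b\alpha$, and let $T_x$ be i.i.d., independent of $\phi$, with $\P(T_x<y)=\exp(-\e^{-\beta y})$. Then
\begin{align*}
1-\E\exp\Bigl(-\sum_{x\notin\Gamma_0(K)}\e^{bX_x(0)}\Bigr)
&=\P\bigl(\exists x\notin\Gamma_0(K):\phi_x+T_x\ge m_N\bigr)\\
&\le\P\bigl(\exists x:T_x\ge K/\alpha,\ \phi_x+T_x\ge m_N\bigr).
\end{align*}
Condition on $(T_x)$. By (A0), Lemma \ref{slepian} allows us to replace $\phi_x$ by the value of $S$ at the first descendant of $x$ in generation $L+\ell$, for a constant $\ell$. Since $m_N=a_{L+\ell}+O(1)$, the bound \eqref{marks2} gives $C\e^{-cK}$.

(iii) We use an argument of Paouris and Valettas \cite{PV}. By tightness and \eqref{subset}, there are $K$ and $\delta_0$ such that the distribution function $D$ of $M_N^{\delta_0}-m_N$ satisfies $D(-K)\le1/4$ and $D(K)\ge3/4$ for large $N$. The maximum is a convex function of the field, so $\Phi^{-1}\circ D$ is concave by Ehrhard's inequality \cite{Eh}. Hence $\Phi^{-1}(D(-u))\le-c(u-K)$ for $u\ge K$. The claim follows, since $M_N^\delta\ge M_N^{\delta_0}$.
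\end{proof}

By (iii) and \eqref{righttail}, all moments of $M_N^\delta-m_N$ are bounded, uniformly in $\delta\in[0,\delta_0]$ and large $N$.

\section{The motion of the clusters}

We first show that, within the critical window, no site comes to the top from far below.

\begin{lemma}\label{entrance}
For all $K\geq0$ and $T>0$,
\[
\lim_{K'\to\infty}\limsup_{N\to\infty}\P\bigl(\exists\tau\le T:\Gamma_\tau(K)\not\subset\Gamma_0(K')\bigr)=0 .
\]
\end{lemma}

\begin{proof}
With $t=\tau/H$, equation \eqref{ou} reads
\begin{equation}\label{xou}
X_x(\tau)=\e^{-t}X_x(0)-\alpha m_N(1-\e^{-t})+\alpha\e^{-t}W_x(\e^{2t}-1).
\end{equation}
Let $X_x(0)\ge-K$, let $\tau\le T$, and let $N$ be large. Given $\phi$, the variable $X_x(\tau)$ is then Gaussian with mean at least $-K-2T$ and variance at most $5T$. By reversibility, for every $A$ and all $K'>K+2T$,
\begin{align*}
\P\bigl(\Gamma_T(K)\not\subset\Gamma_0(K')\bigr)&=\P\bigl(\Gamma_0(K)\not\subset\Gamma_T(K')\bigr)\\
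&\le\P(|\Gamma_0(K)|>A)+A\,\Phi\Bigl(-\frac{K'-K-2T}{\sqrt{5T}}\Bigr).
\end{align*}
By Lemma \ref{static}(i), this proves the claim for the single time $T$.

Now let $\zeta$ be the first time at which $X_x(\zeta)\ge-K$ for some $x\notin\Gamma_0(K')$. On $\{\zeta\le T\}$, the strong Markov property shows that this site lies in $\Gamma_T(K+2T)$ with conditional probability at least $1/2$. Thus $\P(\zeta\le T)\le2\,\P(\Gamma_T(K+2T)\not\subset\Gamma_0(K'))$.
\end{proof}

The second lemma says that the clusters move rigidly and independently. Let $\mathcal B(K)$ be the set of boxes with $h_B(0)\ge-K$. Let $x_B$ be the maximiser of $\phi$ in $B$, and put $Y_B(\tau)=X_{x_B}(\tau)-X_{x_B}(0)$.

\begin{lemma}\label{rigid}
Fix $K$ and $T$. The following quantities tend to zero in probability:
\begin{itemize}
\item[(i)] the Prokhorov distance between the conditional law, given $\phi$, of the paths $(Y_B)_{B\in\mathcal B(K)}$ on $[0,T]$ and the law of $|\mathcal B(K)|$ independent copies of $Y$;
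\item[(ii)] the maximum of $|\e^{X_y(\tau)}-\e^{X_y(0)+Y_B(\tau)}|$ over $B\in\mathcal B(K)$, $y\in B$ and $\tau\le T$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $K'\ge K$, and work on $\mathcal A(K',r)$. By \eqref{xou} and Brownian scaling, uniformly in $y\in\Gamma_0(K')$ and $\tau\le T$,
\[
X_y(\tau)-X_y(0)=2\e^{-\tau/H}\,w_y\bigl(\tfrac H2(\e^{2\tau/H}-1)\bigr)-2\tau+o(1).
\]
Here $(w_y)$ is a Brownian motion with covariance $\Sigma/\ln N$, independent of $\phi$. The restriction of this matrix to $\Gamma_0(K')$ has bounded size. By (A1), its entries are $1+o(1)$ for two sites in the same box and $o(1)$ otherwise. Together with Lemma \ref{static}(i), this proves (i). It also proves (ii) for the sites $y\in\Gamma_0(K')$.

For the other sites, fix $\epsilon>0$. By (i), the maximum of $Y_B(\tau)$ over $B\in\mathcal B(K)$ and $\tau\le T$ is tight. By this and Lemma \ref{entrance}, we can choose $K'$ so that, for large $N$ and with probability at least $1-\epsilon$, both exponentials in (ii) are at most $\epsilon$ for all $y\notin\Gamma_0(K')$.
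\end{proof}

Order statistics are $1$-Lipschitz in the supremum norm, and $h_B(0)+Y_B(\tau)$ is bounded below in probability. So (ii) implies that
\begin{equation}\label{frozen}
h_B(\tau)-h_B(0)-Y_B(\tau)\to0,\qquad\sup_j\bigl|\e^{\Delta^B_j(\tau)}-\e^{\Delta^B_j(0)}\bigr|\to0
\end{equation}
in probability, uniformly in $B\in\mathcal B(K)$ and $\tau\le T$.

The third lemma identifies the stationary states of \eqref{evolve}. It is the form of Liggett's theorem \cite{Li} used in \cite{BL1}. We include a proof, based on the Laplace transform representation of \cite{RA}, because we also need \eqref{mixing}. Let $C_c^+$ denote the non-negative continuous functions on $\mathcal S\times\R$ with compact support. For $f\in C_c^+$, set
\[
\Psi_f^\tau(\eta)=\E\bigl[\e^{-\<\eta(\tau),f\>}\,\big|\,\eta\bigr],\qquad
\Psi_f(Z)=\exp\Bigl(-\int(1-\e^{-f(\sigma,h)})\,Z(d\sigma)\e^{-h}dh\Bigr).
\]

\begin{lemma}\label{liggett}
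Let $\eta$ be an a.s.\ non-zero random element of $\mathcal N$ such that $\eta(\tau)$ has the law of $\eta$ for all $\tau$. Then $\eta$ is a Cox process with intensity $Z(d\sigma)\e^{-h}dh$, where $0<|Z|<\infty$. Moreover, for $f\in C_c^+$,
\begin{equation}\label{mixing}
\Psi^\tau_f(\eta)\to\Psi_f(Z)\quad\text{in probability, as }\tau\to\infty .
\end{equation}
In particular, $Z$ is a.s.\ a function of $\eta$.
\end{lemma}

\begin{proof}
Let $\Lambda_\tau=\E[\eta(\tau)\mid\eta]$. This measure is locally finite by the Borel--Cantelli lemma. We have $\Psi_f^\tau(\eta)=\prod_i(1-u_i)$, where
\[
u_i=\E\bigl[1-\e^{-f(\sigma_i,p_i(\tau))}\,\big|\,\eta\bigr]\le C\tau^{-1/2},\qquad\sum_iu_i=\<\Lambda_\tau,1-\e^{-f}\>.
\]
Since $\e^{-u-u^2}\le1-u\le\e^{-u}$ for $0\le u\le1/2$, it follows that
\begin{equation}\label{poisson}
\bigl|\Psi^\tau_f(\eta)-\exp\bigl(-\<\Lambda_\tau,1-\e^{-f}\>\bigr)\bigr|\le C\tau^{-1/2}.
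\end{equation}
By stationarity, $\E\exp(-\<\Lambda_\tau,1-\e^{-f}\>)\to\E\,\e^{-\<\eta,f\>}$ as $\tau\to\infty$. Taking $1-\e^{-f}=\epsilon g$, with $g\in C_c^+$ and $\epsilon$ small, shows that $\Lambda_\tau$ is vaguely tight as $\tau\to\infty$. If $\Lambda$ is a limit point, then $\eta$ is a Cox process with intensity $\Lambda$.

Let $\mathcal C$ be the set of locally finite measures of the form
\[
\int\bigl(\delta_\sigma\otimes\e^{-\lambda h}dh\bigr)\,\varrho(d\sigma,d\lambda),
\]
with $\varrho$ a measure on $\mathcal S\times\R$. Such a measure gives mass $\int2\lambda^{-1}\sinh(a\lambda)\,d\varrho$ to $\mathcal S\times[-a,a]$. Along a vaguely convergent sequence in $\mathcal C$, the measures $\varrho$ therefore have bounded exponential moments of all orders in $\lambda$. It follows that $\mathcal C$ is closed. By uniqueness of Laplace transforms, $\varrho$ is determined by the measure and depends on it continuously.

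The density of $p+Y(\tau)$ is a constant multiple of $\e^{-h^2/(8\tau)}\e^{-\lambda h}$, with $\lambda=\frac12-\frac p{4\tau}$. So $\e^{h^2/(8\tau)}\Lambda_\tau\in\mathcal C$, and hence $\Lambda\in\mathcal C$ a.s. Let $\varrho$ represent $\Lambda$. Since $\E\,\e^{\lambda Y(\tau)}=\e^{2\tau\lambda(\lambda-1)}$, the process $\eta(\tau)$ is a Cox process whose intensity is represented by $\e^{2\tau\lambda(\lambda-1)}\varrho$. The law of a Cox process determines the law of its intensity, so this measure has the same law as $\varrho$. Letting $\tau\to\infty$, we see that $\varrho$ charges neither $\{\lambda(\lambda-1)>0\}$ nor $\{\lambda(\lambda-1)<0\}$. It does not charge $\{\lambda=0\}$, because $\eta$ has finitely many atoms above height zero. This gives the form of $\Lambda$.

Finally, condition on $Z$. Since $\E\,\e^{Y(\tau)}=1$, the Poisson sum $\sum_iu_i$ has mean $-\ln\Psi_f(Z)$. Its variance is at most $C\tau^{-1/2}$ times this mean. Now \eqref{poisson} yields \eqref{mixing}.
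\end{proof}

\section{Convergence in the critical window}

Whenever we truncate a limiting point process at a height, we avoid the countably many heights at which it has an atom with positive probability.

\begin{proof}[Proof of Theorem \ref{window}]
Tightness follows from the compactness of $\mathcal S$ and the tightness of $X^*(0)$ and $|\Gamma_0(K)|$. The tightness of $X^*(0)$ also shows that $\eta\ne0$ a.s.

Let $\eta_N^K(\tau)$ be the part of $\eta_N(\tau)$ that comes from the boxes in $\mathcal B(K)$. Let $\eta^K(\tau)$ be the part of $\eta(\tau)$ that comes from the atoms with $p_i\ge-K$. By Lemma \ref{rigid}(i) and \eqref{frozen}, the finite family of paths $(q_B,\Delta^B(\cdot),h_B(\cdot))$, $B\in\mathcal B(K)$, converges in law to the family $(\sigma_i,p_i(\cdot))$, $p_i\ge-K$. In particular, $\eta_N^K(\cdot)$ converges in law to $\eta^K(\cdot)$.

We now remove the truncation. For $K<K'<K''$, the convergence just proved gives
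\begin{multline*}
\P\Bigl(\exists i:-K''<p_i<-K',\ \sup_{\tau\le T}p_i(\tau)>-K\Bigr)\\
\le\limsup_N\P\bigl(\exists\tau\le T:\Gamma_\tau(K)\not\subset\Gamma_0(K')\bigr).
\end{multline*}
Let $K''\to\infty$ and apply Lemma \ref{entrance}. With probability tending to one as $K'\to\infty$, the measures $\eta(\tau)$ and $\eta^{K'}(\tau)$ agree above height $-K$ for all $\tau\le T$. So $\eta(\cdot)$ has paths in $C(\R_+,\mathcal N)$. By Lemma \ref{entrance}, the same agreement holds for $\eta_N$ and $\eta_N^{K'}$, in the limit $N\to\infty$ followed by $K'\to\infty$. This proves (ii).

Since $\eta_N(\cdot)$ is stationary, so is $\eta(\cdot)$, and Lemma \ref{liggett} gives the Cox structure. Atoms of $Z$ are excluded as in \cite{BL1,BH}. By Lemma \ref{static}(i), distinct atoms of $\eta$ have distinct locations in $[0,1]^d$, whereas an atom of the projection of $Z$ would produce infinitely many at one location.
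\end{proof}

For $f\in C_c^+$, put $F_{N,f}=\e^{-\<\eta_N(0),f\>}$. Lemmas \ref{entrance} and \ref{rigid} also give a conditional statement that we need in Section 7. For fixed $\tau$,
\begin{equation}\label{conditional}
\lim_{K\to\infty}\limsup_{N\to\infty}\E\bigl|P_{\tau/H}F_{N,f}-\Psi^\tau_f(\eta_N^K(0))\bigr|=0 .
\end{equation}
Indeed, in $\E[\e^{-\<\eta_N(\tau),f\>}\mid\phi]$ we may replace $\eta_N(\tau)$ by $\eta_N^K(\tau)$, then apply \eqref{frozen}, and then Lemma \ref{rigid}(i). Note that $\Psi^\tau_f(\eta^K(0))$ is an a.s.\ continuous function of $\eta$, and that it decreases to $\Psi_f^\tau(\eta)$ as $K\to\infty$.

\begin{proof}[Proof of Theorem \ref{crossover}]
Put $b=\beta/\alpha$ and $\Theta_b(\infty)=0$. We show that, along any sequence with $N\to\infty$ and $\tau_N=t_NH\to\tau\in[0,\infty]$, the expectation in the theorem tends to $\Theta_b(\tau)$. Since $[0,\infty]$ is compact, this implies uniform convergence. We may assume that $\eta_N(0)$ converges in law. By Lemma \ref{static}(ii), the tightness of $X^*(0)$ and stationarity,
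\begin{equation}\label{gibbs}
\lim_{K\to\infty}\limsup_{N\to\infty}\ \sup_{t\ge0}\E\,\mathcal G_{\beta,t}\bigl(\Gamma_{tH}(K)^c\bigr)=0 .
\end{equation}

Suppose first that $\tau=\infty$. By \eqref{gibbs} and \eqref{subset}, it suffices to consider, for fixed $K$ and $\delta$, the event that there are $x\in\Gamma_0(K)\cap V_N^\delta$ and $y\in\Gamma_{\tau_N}(K)\cap V_N^\delta$ with $|x-y|\le r_N$. By Proposition \ref{twotime}, its probability is at most
\[
C\sum_{k\ge\log_2(N/r_N)-1}\bar k^{-5/4}\,\e^{-ck\min(t_N,1)} .
\]
The terms with $k\le L/2$ form a vanishing tail of a convergent series. The others sum to at most $C\e^{-cL\min(t_N,1)/2}$, which also tends to zero.

Now let $\tau<\infty$. By \eqref{gibbs} and Lemma \ref{entrance}, we may condition both Gibbs measures on $\Gamma_0(K')$, with an error that vanishes as $N\to\infty$ and then $K'\to\infty$. On $\mathcal A(K',r)$ and for large $N$, two sites of $\Gamma_0(K')$ are within distance $r_N$ if and only if they lie in the same box.

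For $\beta=\infty$, the limit is therefore the probability that the same index maximises $p_i$ and $p_i(\tau)$; ties have probability zero. This event is invariant under a common shift of the heights, so we may take $|Z|=1$. Let $Y'$ be an independent copy of $Y$, and put
\[
D=\E\bigl[\max(1,\e^{Y'(\tau)-Y(\tau)})\,\big|\,Y\bigr].
\]
Consider an atom that starts at height $h$ and moves by $Y(\tau)$. The number of atoms above it at time $0$ or at time $\tau$ is Poisson with mean $\e^{-h}D$. By the Mecke formula, the required probability is
\[
\E\int\e^{-h}\exp(-\e^{-h}D)\,dh=\E[1/D].
\]
With $Y(\tau)=2\sqrt\tau\,\xi-2\tau$, a Gaussian integration shows that $D$ is the denominator in \eqref{theta}.

For $\beta<\infty$, write $\sigma_i=(q_i,\Delta^i)$. Let $v_i$ be the sum of $\e^{b(p_i+\Delta^i_j)}$ over the $j$ with $p_i+\Delta^i_j\ge-K'$. By Lemma \ref{rigid} and the tightness of the level sets, the probability that the two conditioned samples lie in the same box converges in law to
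\[
\frac{\sum_iv_i^2\,\e^{bY_i(\tau)}}{\sum_iv_i\,\sum_iv_i\,\e^{bY_i(\tau)}} .
\]
The two sums in the denominator increase with $K'$. Their limits are finite, because $\sum_x\e^{bX_x(0)}$ is tight by Lemma \ref{static} and the dynamics is stationary. Moreover $v_i$ increases to $\e^{b\tilde p_i}$, where $\tilde p_i=p_i+b^{-1}\ln\sum_j\e^{b\Delta^i_j}$. Given $Z$, the $\tilde p_i$ form a Poisson process with intensity $\tilde Z\e^{-h}dh$, where $\tilde Z=\int(\sum_j\e^{b\Delta_j})^{1/b}dZ$. This number is positive, and it is finite since $\sum_i\e^{b\tilde p_i}<\infty$. By shift invariance we obtain \eqref{thetab}.

It remains to prove the last assertion, for which only $\tau<\infty$ needs an argument. We claim that
\begin{equation}\label{ties}
\lim_{\epsilon\to0}\limsup_N\P\bigl(\exists\,x\ne y\text{ in }\Gamma_0(K):|X_x(0)-X_y(0)|\le\epsilon\bigr)=0 .
\end{equation}
By the eigenvalue assumption, $\phi$ is the sum of a Gaussian field $\psi$ and of independent i.i.d.\ Gaussians of fixed variance. Given $\psi$, the variable $|\Gamma_0(K)|$ is a sum of independent indicators. Call its conditional mean $A_K$. Since $\P(|\Gamma_0(K)|\le A_K/2\mid\psi)\le4/A_K$, the sequence $A_K$ is tight. A Gaussian density of fixed variance is bounded at $h$ by a constant times its integral over $[h-1,h+1]$. So the conditional expected number of pairs in \eqref{ties} is at most $C\epsilon A_KA_{K+1}$, which proves the claim. By \eqref{ties} and Lemma \ref{rigid}(ii), with probability tending to one, $I(0)$ still maximises $\phi(t_N)$ in its own box. Hence $I(t_N)$ lies in that box only if it equals $I(0)$.
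\end{proof}

\section{Convergence beyond the critical window}

We say that a sequence $F_N$ of square-integrable functions of $\phi$ \emph{has a gap} if
\[
\lim_{J\to\infty}\limsup_{N\to\infty}\sum_{J\le j\le H/J}\|Q_jF_N\|_2^2=0 .
\]
This property passes to limits in the seminorm $\limsup_N\|\cdot\|_2$. To verify it we use Chatterjee's covariance identity \cite{Ch08,Ch14}: for Lipschitz $F$ that is a.s.\ differentiable at $\phi$, and $t>0$,
\begin{equation}\label{covariance}
\sum_{j\ge1}j\,\e^{-jt}\|Q_jF\|_2^2=\e^{-t}\,\E\sum_{x,y}\Sigma(x,y)\,\partial_xF(\phi(0))\,\partial_yF(\phi(t)).
\end{equation}

\begin{proposition}\label{gap}
The sequence $X^*(0)$ has a gap, and so does $F_{N,f}$ for every $f\in C_c^+$.
\end{proposition}

\begin{proof}
For $0<t\le1$, splitting the sum at $k=L/2$ gives
\begin{equation}\label{sum}
\sum_{k=0}^L(1+k)\,\bar k^{-5/4}\e^{-ckt}\le C\bigl(t^{-3/4}+H\e^{-c'tH}\bigr).
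\end{equation}
Suppose that the left-hand side of \eqref{covariance} for $F_N$ is at most a constant times the right-hand side of \eqref{sum}. Taking $t=1/l$, we obtain
\[
\sum_{l\le j<2l}\|Q_jF_N\|_2^2\le C\bigl(l^{-1/4}+(H/l)\,\e^{-c'H/l}\bigr).
\]
Summing over $l=J,2J,4J,\dots$ up to $H/J$ shows that $F_N$ has a gap. It therefore suffices to prove such a bound for suitable approximations of our two sequences.

For the maximum we use $M_N^\delta$ with $0<\delta\le\delta_0$. By \eqref{subset}, tightness and the moment bounds, $\limsup_N\|M_N-M_N^\delta\|_2\to0$ as $\delta\to0$. Let $I^\delta(t)$ be the maximiser of $\phi(t)$ on $V_N^\delta$. Take $\kappa=11/12$ in Proposition \ref{twotime}, and put $s=\bar k^{-3\kappa/2}\e^{-ckt}\le1$. Together with Lemma \ref{static}(iii), we get for every $u\ge0$
\[
\P\bigl((I^\delta(0),I^\delta(t))\in\Pi_k\bigr)\le C\e^{-cu^2}+C\e^{2\alpha u}s .
\]
Choose $u$ with $\e^{-cu^2}=s$. The right-hand side is then at most $Cs^\kappa\le C\bar k^{-5/4}\e^{-c\kappa kt}$. For $F=M_N^\delta$, the right-hand side of \eqref{covariance} equals $\e^{-t}\E\,\Sigma(I^\delta(0),I^\delta(t))$. Since $|\Sigma|\le C(1+k)$ on $\Pi_k$, the required bound follows from \eqref{sum}.

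We turn to $F_{N,f}$. By \eqref{subset}, the tightness of the level sets and uniform approximation, we may assume that
\[
f(q,\Delta,h)=g\bigl(q,h,\Delta_2\vee(-K),\dots,\Delta_l\vee(-K)\bigr).
\]
Here $K\ge1$, and $g\ge0$ is smooth with compact support and vanishes unless $q\in[2\delta,1-2\delta]^d$ and $h>-K$. Let $X_{(a)}$ be the $a$-th largest of the values $X_x(0)$, $x\in V_N^\delta$. Let $\chi:\R\to[0,1]$ be smooth, equal to one on $(-\infty,-K-1]$ and to zero on $[-K,\infty)$. Put $F=F_{N,f}\,\chi(X_{(a)})$. Then $F=F_{N,f}$ unless $|\Gamma_0(K+1)|\ge a$, so $F$ approximates $F_{N,f}$ as $a\to\infty$.

Where $\chi(X_{(a)})\ne0$, fewer than $a$ boxes contribute to $\<\eta_N(0),f\>$. Hence $\sum_x|\partial_xF|$ is bounded uniformly in $N$. Moreover, $\partial_xF=0$ unless $x\in\Gamma_0(2K)\cap V_N^\delta$. So the right-hand side of \eqref{covariance} is at most
\[
C\sum_{k=0}^L(1+k)\,\P\bigl(\exists(x,y)\in\Pi_k:x\in\Gamma_0(2K),\ y\in\Gamma_{tH}(2K)\bigr).
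\]
Proposition \ref{twotime} and \eqref{sum} complete the proof.
\end{proof}

\begin{remark}
With $\kappa$ close to one, the same proof gives, for every $\epsilon>0$ and $0<t\le1$,
\[
\E\,\Sigma(I^\delta(0),I^\delta(t))\le C\bigl(t^{-1/2-\epsilon}+N^{-ct}\ln N\bigr).
\]
For $tH\to\infty$ and $t\to0$, this is of smaller order than the bound $C/t$ that follows from \eqref{chatterjee}. We do not prove a matching lower bound.
\end{remark}

\begin{proof}[Proof of Theorem \ref{beyond}]
Let $(\eta,\eta')$ be a limit point. By Theorem \ref{window} and Lemma \ref{liggett}, both components are Cox processes, and their random measures $Z,Z'$ are functions of them. Let $f,g\in C_c^+$, and write $F=F_{N,f}$ and $G=F_{N,g}$. Along the subsequence,
\[
\E[F\,P_{t_N}G]\to\E\,\e^{-\<\eta,f\>-\<\eta',g\>}.
\]
Fix $\tau$ and put $s=\tau/H$. The operator $P_{t_N}-P_sP_{t_N}P_s$ has norm at most $\sup_j2js\,\e^{-jt_N}\le2s/t_N$, which tends to zero. So we may replace $F$ and $G$ by $P_sF$ and $P_sG$. By \eqref{conditional},
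\[
\E\,\e^{-\<\eta,f\>-\<\eta',g\>}=\E\bigl[\Psi_f^\tau(\eta)\Psi_g^\tau(\eta')\bigr].
\]
By \eqref{mixing}, the right-hand side tends to $\E[\Psi_f(Z)\Psi_g(Z')]$ as $\tau\to\infty$. This is the first assertion.

Now assume that $t_N\to0$. We split the Hermite expansion of $G$ into the ranges $j<J$, $J\le j\le H/J$ and $j>H/J$. Since $\|G\|_2\le1$ and $t_N\geq s$ for large $N$,
\[
\limsup_N\|P_{t_N}G-P_sG\|_2^2\le\limsup_N\sum_{J\le j\le H/J}\|Q_jG\|_2^2+\e^{-2\tau/J}.
\]
By Proposition \ref{gap}, the right-hand side vanishes as $\tau\to\infty$ and then $J\to\infty$. Using \eqref{conditional} and \eqref{mixing} again, we conclude that
\[
\E\,\e^{-\<\eta,f\>-\<\eta',g\>}=\lim_{\tau\to\infty}\E\bigl[\e^{-\<\eta,f\>}\Psi_g^\tau(\eta)\bigr]=\E\bigl[\Psi_f(Z)\Psi_g(Z)\bigr].
\]
Thus $(\eta,\eta')$ has the law of two conditionally independent Poisson processes with the same random intensity. Hence $Z'=Z$ a.s.
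\end{proof}

\begin{proof}[Proof of Theorem \ref{spectrum}]
Put $\psi(\tau)=\frac12\E(R(\tau)-R(0))^2$. The process $R$ has continuous paths and standard Gumbel marginals, so $\psi(\tau)\to0$ as $\tau\to0$. As $\tau\to\infty$, we have $Y(\tau)\to-\infty$ while $\E\,\e^{Y(\tau)}=1$. Therefore
\[
\P(R(0)\le u,\ R(\tau)\le u')=\exp\bigl(-\E\max(\e^{-u},\e^{Y(\tau)-u'})\bigr)\to\exp(-\e^{-u}-\e^{-u'}),
\]
and $\psi(\tau)\to\Var R(0)=\pi^2/6$.

(i) The moments of $X^*$ are bounded, and $J_N/H\to0$. By Theorem \ref{window},
\begin{equation}\label{bernstein}
\int(1-\e^{-\tau x})\,\nu_N(dx)=\tfrac12\E\bigl(X^*(\tau)-X^*(0)\bigr)^2+o(1)\to\psi(\tau).
\end{equation}
This holds along the full sequence, because the limit does not depend on $Z$. The masses of the $\nu_N$ are bounded. No mass escapes to infinity, since $\psi(0+)=0$. No mass escapes to zero, by Proposition \ref{gap}. So every limit point $\nu$ is a finite measure on $(0,\infty)$ with $\int(1-\e^{-\tau x})\,d\nu=\psi(\tau)$. Its mass is $\psi(\infty)=\pi^2/6$, and
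\begin{equation}\label{covR}
\int\e^{-\tau x}\,\nu(dx)=\Cov(R(0),R(\tau)).
\end{equation}
This determines $\nu$ and proves the convergence.

Next, apply \eqref{covariance} to $X^*$ with $t=\tau/H$ and divide by $H$. This gives
\[
\int x\,\e^{-\tau x}\,\nu_N(dx)=2\,\E\Bigl[\frac{\Sigma(I(0),I(\tau/H))}{\ln N}\Bigr]+o(1).
\]
The ratio is bounded, by (A0). By \eqref{subset}, both maximisers lie in $V_N^\delta$ with probability close to one when $\delta$ is small. We apply Theorem \ref{crossover} with $r_N=\ln N$ and with $r_N=N/\ln N$. By (A1), the ratio then converges in law to a Bernoulli variable with mean $\Theta_\infty(\tau)$. This proves \eqref{nu}.

If $\xi\ge\sqrt\tau$, the denominator in \eqref{theta} lies in $[\frac12,2]$. Otherwise it is at least $\frac12\e^{2\tau-2\sqrt\tau\xi}$. Hence
\[
\tfrac12\Phi(-\sqrt\tau)\le\Theta_\infty(\tau)\le4\,\Phi(-\sqrt\tau).
\]
So the left-hand side of \eqref{nu} is of order $\tau^{-1/2}\e^{-\tau/2}$ for large $\tau$. This means that the support of $\nu$ begins at $1/2$, and that there is no atom at this point.

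(ii) Let $U_N=\sum_{j<J_N}Q_jX^*$ and $A_{N,T}=T^{-1}\int_0^TX^*(\tau)\,d\tau$. For $\tau\le T$,
\[
\E\bigl(U_N(\phi(\tau/H))-U_N(\phi)\bigr)^2\le\frac{2TJ_N}H\Var X^*\to0 .
\]
The remainder $X^*-U_N$ is centred, and its covariance at time lag $\tau$ is $\int\e^{-\tau x}d\nu_N$. Since $\nu$ is supported on $[1/2,\infty)$, it follows that
\[
\limsup_N\E(A_{N,T}-U_N)^2\le C/T .
\]
By Theorem \ref{window}, the pair $(X^*,A_{N,T})$ converges in law along the subsequence to
\[
\Bigl(\ln|Z|+R(0),\ \ln|Z|+\frac1T\int_0^TR(\tau)\,d\tau\Bigr).
\]
The time average of $R$ has mean $\gamma$, and its variance is at most $C/T$ by \eqref{covR}. Letting $T\to\infty$, we find that $(X^*,U_N)$ converges in law to $(\ln|Z|+R(0),\ \ln|Z|+\gamma)$. This is the claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABK} L.-P. Arguin, A. Bovier and N. Kistler. Genealogy of extremal particles of branching Brownian motion. \emph{Comm. Pure Appl. Math.} 64 (2011), 1647--1676.

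\bibitem{BL1} M. Biskup and O. Louidor. Extreme local extrema of two-dimensional discrete Gaussian free field. \emph{Comm. Math. Phys.} 345 (2016), 271--304.

\bibitem{BL2} M. Biskup and O. Louidor. Full extremal process, cluster law and freezing for the two-dimensional discrete Gaussian free field. \emph{Adv. Math.} 330 (2018), 589--687.

\bibitem{BH} A. Bovier and L. Hartung. Extended convergence of the extremal process of branching Brownian motion. \emph{Ann. Appl. Probab.} 27 (2017), 1756--1777.

\bibitem{BZ} M. Bramson and O. Zeitouni. Tightness of the recentered maximum of the two-dimensional discrete Gaussian free field. \emph{Comm. Pure Appl. Math.} 65 (2012), 1--20.

\bibitem{BR} B. M. Brown and S. I. Resnick. Extreme values of independent stochastic processes. \emph{J. Appl. Probab.} 14 (1977), 732--739.

\bibitem{Ch08} S. Chatterjee. Chaos, concentration, and multiple valleys. arXiv:0810.4221 (2008).

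\bibitem{Ch14} S. Chatterjee. \emph{Superconcentration and Related Topics}. Springer, 2014.

\bibitem{Di} J. Ding. Exponential and double exponential tails for maximum of two-dimensional discrete Gaussian free field. \emph{Probab. Theory Related Fields} 157 (2013), 285--299.

\bibitem{DRZ} J. Ding, R. Roy and O. Zeitouni. Convergence of the centered maximum of log-correlated Gaussian fields. \emph{Ann. Probab.} 45 (2017), 3886--3928.

\bibitem{DZ} J. Ding and O. Zeitouni. Extreme values for two-dimensional discrete Gaussian free field. \emph{Ann. Probab.} 42 (2014), 1480--1515.

\bibitem{DRS} C. Dombry, M. Ribatet and S. Stoev. Probabilities of concurrent extremes. \emph{J. Amer. Statist. Assoc.} 113 (2018), 1565--1582.

\bibitem{Eh} A. Ehrhard. Sym\'etrisation dans l'espace de Gauss. \emph{Math. Scand.} 53 (1983), 281--301.

\bibitem{GH} S. Ganguly and A. Hammond. Stability and chaos in dynamical last passage percolation. \emph{Commun. Amer. Math. Soc.} 4 (2024), 387--479.

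\bibitem{GLZ} H. Ge, X. Li and J. Zhao. Preprint on the extremal process of the four-dimensional membrane model (2025).

\bibitem{Li} T. M. Liggett. Random invariant measures for Markov chains, and independent particle systems. \emph{Z. Wahrsch. Verw. Gebiete} 45 (1978), 297--313.

\bibitem{Ma} B. Mallein. Asymptotic of the maximal displacement in a branching random walk. \emph{Graduate J. Math.} 1 (2016), 92--104.

\bibitem{PV} G. Paouris and P. Valettas. A Gaussian small deviation inequality for convex functions. \emph{Ann. Probab.} 46 (2018), 1441--1454.

\bibitem{RA} A. Ruzmaikina and M. Aizenman. Characterization of invariant measures at the leading edge for competing particle systems. \emph{Ann. Probab.} 33 (2005), 82--113.

\bibitem{Sc} F. Schweiger. The maximum of the four-dimensional membrane model. \emph{Ann. Probab.} 48 (2020), 714--741.

\bibitem{Su} E. Subag. The geometry of the Gibbs measure of pure spherical spin glasses. \emph{Invent. Math.} 210 (2017), 135--209.

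\end{thebibliography}

\end{document}
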